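\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HT}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\ds}{\partial_x}
\newcommand{\cc}{\mathrm{c.c.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Blow-up for Benjamin-Ono type equations]
{Finite time blow-up for third order Benjamin-Ono type equations on the torus}
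\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The third order Benjamin-Ono type equations on the torus are locally well-posed for all coefficients, and globally well-posed for the integrable ones. We show that real analytic solutions blow up in finite time for coefficients arbitrarily close to the integrable ones. For such coefficients the Sobolev norms can also follow any prescribed law, subject to a Lipschitz condition. The singularity is produced by infinitely many inelastic collisions of three solitons running around the torus.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the global behavior of real valued solutions to
\begin{align}
\label{BO1}
&\partial_t u-\ds^3u+u^2\ds u+c_1\ds(u\HT\ds u)+c_2\HT\ds(u\ds u)=0,\\
\label{BO2}
&u(0,x)=\varphi(x),\qquad x\in\T=\R/2\pi\Z.
\end{align}
Here $c_1,c_2\in\R$, and the Hilbert transform $\HT$ is the Fourier multiplier $-i\operatorname{sgn}k$. For $c_1=c_2=\pm\sqrt3/2$ the equation belongs to the integrable Benjamin-Ono hierarchy.

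The Benjamin-Ono equation itself is globally well-posed in $H^s$ for $s>-1/2$, by G\'erard-Kappeler-Topalov \cite{GKT} and Killip-Laurens-Vi\c{s}an \cite{KLV}. On the line, a Hamiltonian third order model was treated by Linares-Pilod-Ponce \cite{LPP} and by Molinet-Pilod \cite{MP}, who obtained global solutions in $H^1$. G\'erard-He \cite{GH} gave an explicit formula for the flows of the hierarchy.

On the torus, Tanaka \cite{Ta} proved that \eqref{BO1}--\eqref{BO2} is locally well-posed in $H^s(\T)$, $s>5/2$, with uniqueness in $C([0,T];H^s)$, for all $c_1,c_2$. In the integrable case he deduced global well-posedness for $s\ge3$, and Gassot \cite{Ga} extended the flow of that case to the sharp range $s\ge0$ for data of mean zero. This leaves the question whether the local solutions are global for the other coefficients. The $L^2$ norm is subcritical for the scaling $\lambda u(\lambda^3t,\lambda x)$, but it is conserved only if $c_1=c_2$. We know of no earlier example, for any coefficients, of a smooth real solution of \eqref{BO1} with unbounded Sobolev norms.

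We answer the question in the negative, along a line through each integrable point. Let
\[
P_y(x)=\frac{\sinh y}{\cosh y-\cos x}=\sum_{n\in\Z}e^{-|n|y}e^{inx},\qquad y>0,
\]
and let $\M$ be the set of the real analytic functions
\[
m-(c_1+c_2)\sum_{j=1}^NP_{y_j}(x-x_j),\qquad N\ge1,\ m\in\R,\ x_j\in\T,\ y_j>0.
\]
We write $f\sim g$ if $f/g$ lies between two positive constants.

\begin{thm}\label{main}
Let $|c_1+c_2|=\sqrt3$.

(i) If $c_1\ne c_2$ and $c_1\ne0$, there are $\varphi\in\M$ and $T\in(0,\infty)$ such that the solution of \eqref{BO1}--\eqref{BO2} exists on $[0,T)$ and, for every $s>-1/2$,
\[
\|u(t)\|_{H^s}\sim(T-t)^{-s-1/2},\qquad 0\le t<T.
\]

(ii) If $c_1=c_2$ or $c_1=0$, every solution with $\varphi\in\M$ is global.
\end{thm}

For $c_2\neq0$, part (i) is a special case of the next result.

\begin{thm}\label{main2}
Let $|c_1+c_2|=\sqrt3$ and $c_1c_2(c_1-c_2)\ne0$. Let $0<T\le\infty$, and let $\eta:[0,T)\to(0,\infty)$ be any bounded Lipschitz function. Then \eqref{BO1} has a smooth solution on $[0,T)$, with values in $\M$, such that for every $s>-1/2$
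\[
\|u(t)\|_{H^s}\sim\eta(t)^{-s-1/2},\qquad 0\le t<T.
\]
\end{thm}

Thus one equation has solutions that blow up at each rate $\eta=(T-t)^\nu$ with $\nu\ge1$, or at the rate $\eta=e^{-1/(T-t)}$. It also has global solutions whose norms tend to infinity arbitrarily fast or arbitrarily slowly, and unbounded global solutions which return to a bounded set infinitely often. The scale invariant $L^1$ norm of these solutions is constant. The rate in Theorem \ref{main} is the slowest possible in $\M$, as we show in Section 2. Together with the global result of \cite{Ta}, Theorem \ref{main} gives the following.

\begin{cor}
Let $|c_1+c_2|=\sqrt3$, $c_1\ne0$ and $s\ge3$. Then \eqref{BO1}--\eqref{BO2} is globally well-posed in $H^s(\T)$ if and only if $c_1=c_2$.
\end{cor}

We make no claim for $|c_1+c_2|\ne\sqrt3$, or for data outside $\M$ when $c_1=0$.

Let us describe the mechanism. The set $\M$ is invariant whenever $|c_1+c_2|=\sqrt3$. We use three narrow solitons, of total width $Y=y_1+y_2+y_3\ll1$, which run with speeds of order $Y^{-2}$ over a wide wave $w$. Collisions alone cannot make them concentrate: a collision of two solitons is elastic, and every collision preserves $Y$. However, a collision of three solitons redistributes the widths. Moreover, during a flight from a point $X$ to a point $X^+$ the solitons exchange with the wide wave an amount of width proportional to
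\[
(y_1^2+y_2^2+y_3^2)\,(w(X^+)-w(X)).
\]
We arrange triple collisions which raise $\sum y_j^2$ at the crest of $w$ and lower it at the trough, or conversely. The resulting cycle lasts a time of order $Y^2$ and changes $1/Y$ by an amount of order one, with the sign of our choice. After $n$ cycles we can have $Y\sim1/n$, and $\sum n^{-2}$ is finite.

Pole expansions go back to Chen-Lee-Pereira \cite{CLP} and Case \cite{Ca} for the Benjamin-Ono equation, and to Matsuno \cite{Ma1,Ma2} for the integrable higher order equation and related nonlocal equations. Blow-up is known for some $L^2$-critical relatives of \eqref{BO1}, by mechanisms different from ours: see Martel-Pilod \cite{MaPi}, Kim-Kim-Kwon \cite{KKK} and, with rational data on the torus, Chen-Lenzmann \cite{CL}. Inelasticity of a soliton collision was proved by Martel-Merle \cite{MaMe} for the quartic KdV equation. The idea of building a singularity from infinitely many close encounters comes from celestial mechanics (Mather-McGehee \cite{MM}, Xia \cite{Xia}), and so does the shadowing of collision chains (Bolotin-MacKay \cite{BM}). Growth by switching between two adiabatic regimes appears in Gelfreich-Turaev \cite{GT}.

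Section 2 derives the motion of the poles and settles the cases $c_1c_2(c_1-c_2)=0$. Section 3 analyzes collisions on the line. Section 4 joins these collisions on the torus and proves Theorem \ref{main2}.

\section{Notations, preliminaries and pole dynamics}

Let $D=\HT\ds$ and $\LR{x}=(1+x^2)^{1/2}$. A prime denotes $\ds$, a dot denotes the time derivative, and $\cc$ is the complex conjugate of the preceding expression. Let $c=c_1+c_2=\pm\sqrt3$ and put
\[
v(t,x)=-c^{-1}u(t,-x),\qquad a=cc_1,\qquad b=cc_2 .
\]
Then $a+b=3$, and \eqref{BO1} becomes $\partial_tv=\Phi(v)'$, where
\begin{equation}\label{flux}
\Phi(v)=-v''+v^3-3vDv+b\Gamma(v),\qquad \Gamma(v)=vDv-\tfrac12D(v^2).
\end{equation}
We consider
\begin{equation}\label{ansatz}
v=m+\sum_{j=1}^NP_{y_j}(x-x_j)=m+\sum_{j=1}^N\Big(\frac i2\cot\frac{x-z_j}2+\cc\Big).
\end{equation}
We call $z_j=x_j-iy_j$ the poles and $y_j$ the widths. Functions of this kind are identified with their meromorphic extensions in $x$. Set $\wp(z)=(2\sin(z/2))^{-2}$.

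\begin{prop}\label{poles}
A solution which has the form \eqref{ansatz} at one time keeps this form, with the same $m$, $N$ and $\sum y_j$. It exists as long as $\min y_j$ stays away from zero. While the poles are distinct modulo $2\pi$, the equation is equivalent to $\dot z_j=V_j$, where
\begin{equation}\label{V1}
\begin{aligned}
V_j&=-3r_j^2-\frac14-3\sum_{k\ne j}\wp(z_j-z_k)+(b-a)\sum_k\wp(z_j-\bar z_k),\\
r_j&=m+\frac i2\sum_{k\ne j}\cot\frac{z_j-z_k}2-\frac i2\sum_k\cot\frac{z_j-\bar z_k}2 .
\end{aligned}
\end{equation}
In terms of $w=v-P_{y_j}(\cdot-x_j)$,
\begin{equation}\label{V2}
V_j=-\frac b{2\sinh^2y_j}-1-\big(3w\coth y_j+3w^2-aDw+ibw'\big)(z_j).
\end{equation}
\end{prop}

\begin{proof}
Suppose first that the poles are distinct. The operator $D$ acts as $-i\ds$ on the partial fractions with poles in the lower half plane, and as $i\ds$ on their conjugates. With $X=x-z_j$, write
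\[
v=iX^{-1}+r_j+v_1X+O(X^2),\qquad Dv=-X^{-2}+h_0+O(X).
\]
Modulo bounded terms, $v''=2iX^{-3}$ and
\begin{align*}
v^3&=-iX^{-3}-3r_jX^{-2}+(3ir_j^2-3v_1)X^{-1},\\
vDv&=-iX^{-3}-r_jX^{-2}+(ih_0-v_1)X^{-1},\\
\tfrac12D(v^2)&=-iX^{-3}-r_jX^{-2}.
\end{align*}
Hence $\Phi(v)$ has at most a simple pole at $z_j$, with residue $-iV_j$, where $V_j=-3r_j^2+ah_0-ibv_1$. Inserting the values of $h_0$ and $v_1$ gives \eqref{V1} and \eqref{V2}. Since $\Phi(v)$ is periodic and bounded as $\Im x\to\pm\infty$,
\[
\Phi(v)=\text{const}-\sum_j\Big(\frac i2V_j\cot\frac{x-z_j}2+\cc\Big).
\]
So $\partial_tv=\Phi(v)'$ is equivalent to $\dot z_j=V_j$.

The sum $\sum_{j,k}\wp(z_j-\bar z_k)$ is real, so $\Im\sum V_j$ does not depend on $b$. For $b=0$ we have $\Phi(v)\to m^3$ at both ends $\Im x\to\pm\infty$. Its residues in a period strip therefore add up to zero, which says that $\Im\sum V_j=0$.

To allow multiple poles, we use the Fourier coefficients $\sum_je^{-inz_j}$, $1\le n\le N$, as coordinates. By Newton's identities they range over an open subset of $\mathbb C^N$, and $v$ depends smoothly on them. The corresponding coefficients of $\Phi(v)'$ define a smooth vector field on this set. The derivatives of $v$ and of $\sum y_j$ along this field equal $\Phi(v)'$ and $0$ on a dense subset, hence everywhere. The uniqueness theorem of \cite{Ta} finishes the proof.
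\end{proof}

For fixed $N$ and $\sum y_j$ we have
\begin{equation}\label{norm}
\|v-m\|_{H^s}\sim(\min y_j)^{-s-1/2},\qquad s>-1/2.
\end{equation}
Indeed, the upper bounds follow from the Fourier series of $P_y$, and the lower bound for $s=0$ from $P_y>0$. The other lower bounds follow by interpolating $L^2$ between $H^s$ and a space whose index has the opposite sign.

The next lemma computes the exchange of width between two scales.

\begin{lem}\label{exchange}
Suppose that $Y=y_1+\dots+y_n\le\delta$ and that $y_k\ge2\delta$ for $k>n$. Let $w=m+\sum_{k>n}P_{y_k}(\cdot-x_k)$. Then
\[
\dot Y=-a\sum_{j\le n}w'(x_j)+O(Y),
\]
with a constant depending only on $a,\delta,m,N$.
\end{lem}

\begin{proof}
By continuity we may assume that the poles are distinct. Put $f=v-w$. Then $f$ and $f'$ are $O(Y)$ on $\{\Im z\le-2\delta\}$. For $k>n$ let $\tilde V_k,\tilde r_k$ be the quantities \eqref{V1} associated with $w$. Since $-3+b-a=-2a$,
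\[
V_k=\tilde V_k-6\tilde r_kf(z_k)-2a\sum_{j\le n}\wp(z_k-x_j)+O(Y).
\]
In $\sum_k\tilde r_kf(z_k)$ the singular terms pair into $\frac i2(f(z_k)-f(z_l))\cot\frac{z_k-z_l}2$, so this sum is $O(Y)$. Now use $\dot Y=\Im\sum_{k>n}V_k$, $\Im\sum\tilde V_k=0$ and $w'(x)=2\Im\sum_{k>n}\wp(x-z_k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $c_1c_2(c_1-c_2)=0$]
If $a=b$, the $L^2$ norm is conserved, and \eqref{norm} bounds the widths from below.

Next, consider any solution \eqref{ansatz} with a finite maximal time $T$, and order the widths increasingly. Let $n$ be the largest index with $\inf_{[0,T)}y_n=0$. Then $n<N$, and $y_{n+1}\ge2\delta$ for some $\delta>0$. The sum $Y=y_1+\dots+y_n$ satisfies $\liminf_{t\to T}Y=0$, and Lemma \ref{exchange} applies whenever $Y\le\delta$. For $a=0$ it gives $|\dot Y|\le CY$, a contradiction. With the symmetry $(t,x)\mapsto(-t,-x)$, this proves (ii). For general $a$ it gives $Y\le C(T-t)$ near $T$, so no solution in $\M$ blows up more slowly than in (i).

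Finally let $b=0$. Take $m=-1$ and two poles $x_1-iy$ and $x_0-i(1-y)$, and put $\phi=x_1-x_0$. Introduce a new time by $dt=y\,d\sigma$. By \eqref{V2} we obtain a planar system which is smooth near $y=0$:
\[
\frac{d\phi}{d\sigma}=-3(P_1(\phi)-1)+O(y),\qquad\frac{dy}{d\sigma}=-3P_1'(\phi)y+O(y^2).
\]
Choose $\phi_*$ with $P_1(\phi_*)=1$ and $P_1'(\phi_*)>0$. Then $(\phi_*,0)$ is a sink. Along a nearby orbit with $y>0$ we have $y\to0$ and $\dot y\to-3P_1'(\phi_*)$. Hence $y\sim T-t$ for a finite $T$, and \eqref{norm} gives (i).
\end{proof}

From now on $ab(a-b)\ne0$, and we put $\ga=2/b$. After a change of the unit of time, and a reflection in $x$ if $b>0$, the poles obey $\dot z=-\ga V$. We keep this normalization in the rest of the paper.

\section{Collision estimates}

At small scales the torus is replaced by the line. In this section a pole represents the soliton $i/(x-z_j)+\cc$, integrals are taken over $x\in\R$, and
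\begin{gather*}
V_j=-3r_j^2-3\sum_{k\ne j}(z_j-z_k)^{-2}+\frac{b-a}2W_j,\\
W_j=2\sum_k(z_j-\bar z_k)^{-2},\qquad
r_j=\sum_{k\ne j}\frac i{z_j-z_k}-\sum_k\frac i{z_j-\bar z_k}.
\end{gather*}
We regard $V$ and $W$ as real vector fields acting on functions of the poles. The residue computation of Proposition \ref{poles} applies on the line as well. It shows that both fields preserve $\sum y_j$, and that every sum of solitons $w$ satisfies
\begin{equation}\label{VW}
\Phi(w)=\sum_k\frac{-iV_k}{x-z_k}+\cc,\qquad
\Gamma(w)=\sum_k\frac{-iW_k}{x-z_k}+\cc
\end{equation}
In particular $Vw=\Phi(w)'$ and $Ww=\Gamma(w)'$. If $z=x-iy$ is one pole and $w$ is the sum of the other solitons, then
\begin{equation}\label{one}
\dot z=y^{-2}+\ga\big(3y^{-1}w+g+ibw'\big)(z),\qquad g=3w^2-ah,\quad h=Dw.
\end{equation}
The system is invariant under real translations, the scaling $\lambda z(t/\lambda^3)$ and the reversal $-\bar z(-t)$.

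We begin with two poles $z_2,z_3$ with $y_2<y_3$. Define $L=y_2+y_3$, $d+i\rho=(z_2-z_3)/L$, and
\[
A=\frac1{1-\rho^2}=\frac{L^2}{4y_2y_3},\qquad B=\frac1{1+d^2},\qquad E=A^2+B^2+\ga aAB.
\]
Fix $E_0$ so large that $E>E_0$ and $A\ge1\ge B\ge0$ imply $A>2+|\ga a|$.

\begin{lem}\label{two}
The motion of two poles preserves $L$ and $E$. If $E>E_0$, then $\dot d$ is bounded below by a positive constant, and the widths are smooth functions of $L$, $E$ and $B\in[0,1]$. In particular they have the same limits as $t\to\pm\infty$. Moreover
\begin{equation}\label{WA}
WA=WB=16L^{-3}\rho dA^2B^2 .
\end{equation}
\end{lem}

\begin{proof}
By scaling let $L=1$. Using $d^2+\rho^2=(A-B)/(AB)$, we find
\[
r_2+r_3=2(A+B),\quad r_2-r_3=2\,\frac{\rho A^2+idB^2}{A-B},\quad W_2-W_3=-8\rho A^2+8idB^2 .
\]
This gives \eqref{WA} and
\[
\dot d=\frac{8\rho A^2(2A+\ga aB)}{A-B},\qquad\dot\rho=\frac{8dB^2(2B+\ga aA)}{A-B}.
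\]
Since $\dot A=2\rho A^2\dot\rho$ and $\dot B=-2dB^2\dot d$, we get $\dot E=0$. The rest follows from $\partial_AE=2A+\ga aB>0$.
\end{proof}

We turn to three poles. Let
\[
\Sigma=\{\om\in\R^3:\ 0<\om_1<\om_2<\om_3,\ \om_1+\om_2+\om_3=1\}.
\]
A triple of widths is called \emph{separated} if each of its three pairs has $A^2>E_0$. Along a solution we put $\xi_j=x_j-t/y_j^2$.

\begin{prop}\label{three}
There are nonempty open sets $O\subset\Omega\subset\Sigma$ of separated triples and a number $M>0$ with the following properties.

(i) For $(\om,\beta)\in\Omega\times\R$ there is a unique solution $Z(t;\om,\beta)$ such that $(y,\xi)\to(\om,(0,\beta,0))$ as $t\to-\infty$. It is global, it has $y_1<y_2<y_3$, and $(y,\xi)$ has a limit as $t\to+\infty$. Both $Z$ and this limit are real analytic in $(\om,\beta)$. We denote the limit of $y$ by $S(\om,\beta)\in\Sigma$.

(ii) For each $\om\in\Omega$ the three functions $\beta\mapsto S_j(\om,\beta)^{-2}$ are linearly independent.

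(iii) For any $\om^0,\om^4\in O$ there are $\om^1,\om^2,\om^3\in\Omega$ and $\beta_i\in(-M,M)$ such that $\om^i=S(\om^{i-1},\beta_i)$ for $1\le i\le4$.
\end{prop}

The proof takes place in the regime where the first soliton is much narrower than the other two. We need two lemmas. Let $E(\om)$ be the value of $A^2$ for the pair $(\om_2,\om_3)$. Then $(\om_1,E(\om))$ are coordinates on $\Sigma$. Put $E_*=E_0+2$ and
\[
\Omega_\e=\{\om\in\Sigma:\ |\om_1-\e|<\e^2,\ |E(\om)-E_*|<\e\}.
\]
We write $z_1=x-iy$, and $L,d,A,B,E$ refer to the pair $(z_2,z_3)$. Let $\zeta(\beta)$ be the value at $t=0$ of the two-pole solution with $L=1$, $E=E_*$ and $\xi\to(\beta,0)$ as $t\to-\infty$. A change of $\beta$ amounts to translations in $t$ and $x$. Hence $d$ takes all real values on the curve $\zeta$.

\begin{lem}\label{exist}
For small $\e$, Proposition \ref{three} (i) holds with $\Omega=\Omega_\e$. Along $Z$ we have $y=\e+O(\e^2)$, $\dot x=\e^{-2}(1+O(\e))$ and $E=E_*+O(\e)$. If $\beta$ is bounded, then $|x_2|+|x_3|\le C(1+\e^2|x|)$, and $(z_2,z_3)\to\zeta(\beta)$ as $\e\to0$, uniformly for bounded $x$.
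\end{lem}

\begin{proof}
Suppose that the widths lie in a compact set of distinct positive values and that all distances are at least $c|t|$ for some $c>0$. Then \eqref{one} gives $\dot x_j=y_j^{-2}+O(t^{-2})$ and $\dot y_j=O(|t|^{-3})$, because $w$ and $g$ are real on the real axis. Therefore
\begin{equation}\label{far}
\dot y_j=O(|t|^{-3}),\qquad\dot\xi_j=O(t^{-2}).
\end{equation}
The right hand sides are rational in the variables $y_k,\xi_k$, and the bounds persist in a small complex neighborhood. By the contraction principle, the limits at $\pm\infty$ exist, can be prescribed, and are local analytic coordinates for the solutions. The same applies to two poles.

Let $\varrho=\LR{x-x_2}^{-2}+\LR{x-x_3}^{-2}$. As long as $\e/2\le y\le2\e$ and $|E-E_*|\le1$, we have $\dot x=y^{-2}(1+O(\e))$ and $\dot y=O(\varrho)$. Also $(z_2,z_3)$ solves the two-pole system up to $O(\varrho)$, so its velocity is bounded. Thus $\int\varrho\,dt=O(\e^2)$, and $y$ and $E$ vary by $O(\e^2)$. By continuity these bounds hold for all $t$. Lemma \ref{two} gives $\dot d\ge c-C\varrho$. Hence all distances grow linearly, and (i) follows from \eqref{far}.

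Now let $\beta$ be bounded, and let $t_0$ be large but independent of $\e$. For $t\le-t_0$, as long as $\xi$ is bounded, we have $|x-x_k|\sim|t|/\e^2$ for $k=2,3$. Then \eqref{one} gives $\dot\xi_1=O(\e^3t^{-2})$, and the first soliton changes the equations for $(y_k,\xi_k)$ by $O(\e^4t^{-2})$. By \eqref{far} for two poles and Gronwall's inequality, $\xi$ does stay bounded, and the pair converges to the two-pole solution at $t=-t_0$. This convergence extends to $[-t_0,t_0]$ since $\int\varrho\,dt\to0$. Finally $\e^2x(-t_0)\to-t_0$, so $x$ vanishes at a time $o(1)$. The remaining claims follow.
\end{proof}

Let $w$ be the sum of the solitons with poles $z_2,z_3$, let $h=Dw$, and put $J=\int ww'h$.

\begin{lem}\label{inelastic}
On the curve $\zeta$ we have $J=-64\pi\rho dA^2B^2$. As $\e\to0$, uniformly for $\om\in\Omega_\e$ and bounded $\beta$,
\[
\frac1{S_1(\om,\beta)}-\frac1{\om_1}=\e^n(f_1+o(1)),\qquad E(S(\om,\beta))-E(\om)=\e^3(f_2+o(1)).
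\]
Here $f_1,f_2$ are evaluated at $\zeta(\beta)$, $f_2=\frac32\ga^3a(b-a)(A+B)J$, and
\begin{align*}
n&=3,& f_1&=2\ga^2(b-a)(3-4a)J&&\text{if }a\ne3/4,\\
n&=4,& f_1&=\tfrac{128}{27}\big(8(A+B)-1\big)J&&\text{if }a=3/4.
\end{align*}
\end{lem}

\begin{proof}
We add correction terms to $1/y$ and to $E$ until we meet a term with nonzero integral. In this proof $V,W,r_k$ refer to the pair alone, $\Phi=\Phi(w)$, $\Gamma=\Gamma(w)$, $X_k=x-z_k$ and $\partial^{-1}=\int_{-\infty}^x$. Derivatives and integrals in $x$ are taken with $z_2,z_3$ fixed.

\smallskip\noindent\emph{Step 1. Expansion in $y$.}
Taylor's formula in \eqref{one} gives
\[
y^2\dot x=1+\ga\sum_{j\ge1}y^jF_j,\qquad\dot y=-\ga\sum_{j\ge0}y^jG_j,
\]
where every $G_j$ has integral zero and
\begin{align*}
(F_1,F_2,F_3,F_4)&=\big(3w,\ g,\ \tfrac{b-a}2w'',\ -\tfrac12g''\big),\\
(G_0,G_1,G_2,G_3)&=\big(-aw',\ -g',\ \tfrac{1-b}2w''',\ \tfrac16g'''\big).
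\end{align*}
For $k=2,3$, with $e_k=2y/(X_k^2+y^2)$,
\[
-\ga^{-1}\dot z_k=V_k-6r_ke_k-3e_k^2-3(X_k-iy)^{-2}+(b-a)(X_k+iy)^{-2}.
\]
We write this vector field as $\sum y^j\V_j$. Then $\V_0=V+\V_*$, and the components of $\V_*$ and $\V_1$ are $-2aX_k^{-2}$ and $-12r_kX_k^{-2}-4ibX_k^{-3}$. The components of $\V_*$ and of each $\V_j$, $j\ge1$, are combinations of $X_k^{-l}$ with $l\ge2$. We have
\[
w=\sum iX_k^{-1}+\cc,\quad h=-\sum X_k^{-2}+\cc,\quad w^2=\sum(2ir_kX_k^{-1}-X_k^{-2})+\cc
\]
Together with $VE=0$, this gives $\int\V_jw=\int\V_jh=\int\V_jE=0$ for all $j$, and
\begin{equation}\label{Vw}
\V_0w=\Phi'+\tfrac a3w''',\quad\V_0h=D\Phi'+\tfrac a6h''',\quad\V_1w=(w^2)'''+(\tfrac b6-1)h'''.
\end{equation}

\smallskip\noindent\emph{Step 2. Decay.}
By Lemma \ref{exist} the solution stays in a region where $|x_2|,|x_3|\le C+|x|/2$ and $(y_2,y_3)$ lies in a compact subset of $\{0<y_2<y_3\}$. Let $\OO_l$ be the class of functions of $(x,z_2,z_3)$ which are $O(\LR{x}^{-l})$ in this region, together with all their derivatives. If $f\in\OO_3$ and $\int f=0$ for all $z_2,z_3$, then $\partial^{-1}f\in\OO_2$.

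Clearly $w',h'\in\OO_3$. A sum $\sum\alpha_kX_k^{-2}+\cc$ also lies in $\OO_3$ if $\alpha_k=O(1)$ and $\Re\alpha_2=-\Re\alpha_3=O(\LR{d}^{-1})$, with the same bounds for the derivatives. Indeed, $\Im X_k^{-2}=O(\LR{x}^{-3})$ and $X_2^{-2}-X_3^{-2}=O(\LR{d}\LR{x}^{-3})$. This applies to $\Phi'$ and $\Gamma'$, by \eqref{VW} and the formulas in the proof of Lemma \ref{two}. It applies to $\V_0E=\V_*E$ because $\partial_{x_2}E=-\partial_{x_3}E=O(\LR{d}^{-3})$.

\smallskip\noindent\emph{Step 3. Some integrals.}
Put $K_1=\int w^2w'h$ and $K_2=\int(w')^3$. Write $w=p+\bar p$ with $p=\sum iX_k^{-1}$, so that $h=-ip'+i\bar p'$. Since $\int(p')^3=0$, we have $\int w'h^2=K_2/3$. Integration by parts and $D^2=-\ds^2$ then give
\begin{equation}\label{ints}
\int w^2w'''=K_2,\quad\int w\Gamma'=-2J,\quad\int w^2\Gamma'=-2K_1,\quad\int h\Gamma'=-\frac{K_2}3.
\end{equation}
Let $L=1$. Plancherel's theorem, and the identity $f^2=Df+f/y_k$ for a single soliton $f$ of width $y_k$, give
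\begin{gather*}
\int w^2=8\pi(A+B),\qquad\int wh=8\pi(2A^2+2B^2-A-B),\\
\int w^3=24\pi(2A^2+2AB+2B^2-A-B).
\end{gather*}
Apply $W$ to these three identities, and use $Ww=\Gamma'$, \eqref{WA} and \eqref{ints}. We get, for $L=1$,
\begin{equation}\label{JK}
J=-4\pi WA,\quad K_2=(12(A+B)-6)J,\quad K_1=(6(A+B)-2)J.
\end{equation}
The first identity is the asserted formula for $J$.

\smallskip\noindent\emph{Step 4. The change of $E$.}
Let $H=\V_0E$. By Steps 1 and 2,
\[
y^2\frac d{dt}\big(E+\ga y^2\partial^{-1}H\big)
=y^3\big(3\ga^2wH+2\ga^2aw'\partial^{-1}H-\ga\V_1E\big)+O(y^4\LR{x}^{-2}).
\]
Along the solution $dt=y^2(1+O(\e))dx$, and the correction term vanishes at $t=\pm\infty$. By Lemma \ref{exist} and dominated convergence, the total change of $E$ divided by $\e^3$ tends to $\ga^2(b-a)\int wH$, evaluated at $\zeta(\beta)$. By residues $\int wX_k^{-2}=\pi W_k$. Hence
\[
\int wH=-2\pi aWE=-6\pi\ga a(A+B)WA,
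\]
and \eqref{JK} gives $f_2$.

\smallskip\noindent\emph{Step 5. The change of $1/y$.}
Define recursively, with $\V_{-1}=0$,
\[
R_l=\ga\Big\{G_l+\sum_{0\le j<l}\big(F_{l-j}I_j'-jG_{l-1-j}I_j-\V_{l-2-j}I_j\big)\Big\},\qquad I_l=-\partial^{-1}R_l.
\]
If $I_0,\dots,I_{n-1}\in\OO_2$, then
\[
y^2\frac d{dt}\Big(\frac1y+\sum_{j<n}y^jI_j\Big)=y^nR_n+O(y^{n+1}\LR{x}^{-2}).
\]
As in Step 4, the total change of $1/y$ is then $\e^n(\int R_n+o(1))$. Put $\kappa=\frac32\ga^2(b-a)$. From \eqref{flux}, \eqref{Vw} and $\ga b=2$ we find
\begin{gather*}
I_0=\ga aw,\qquad I_1=\kappa w^2-\ga ah,\\
I_2=\ga\big(1-\tfrac76a\big)w''-\tfrac13\ga\kappa(6+a)w^3+2\ga a\Gamma-\ga^2a(b-a)\partial^{-1}(hw').
\end{gather*}
These belong to $\OO_2$, since $\int hw'=0$. Next,
\begin{equation}\label{R3}
\ga^{-1}R_3=G_3+F_3I_0'+(gI_1)'+(3wI_2'+2aw'I_2)-\V_1I_0-\V_0I_1\in\OO_3 .
\end{equation}
By \eqref{Vw} and \eqref{ints}, $\int w\V_0w=(a-b)J$ and $\int wI_2'=-(4\ga a+\ga^2a(b-a))J$. Therefore
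\[
\int R_3=\ga(b-a)\int wI_2'-2\ga\kappa\int w\V_0w=2\ga^2(b-a)(3-4a)J.
\]
This proves the lemma for $a\ne3/4$.

\smallskip\noindent\emph{Step 6. The case $a=3/4$.}
Now $\int R_3$ vanishes identically, so $I_3\in\OO_2$, and we must compute $\int R_4$. We have $b=9/4$, $\ga=8/9$ and
\[
I_0=\tfrac23w,\quad I_1=\tfrac{16}9w^2-\tfrac23h,\quad I_2=\tfrac19w''-\tfrac{32}9w^3+\tfrac43\Gamma-\tfrac89\partial^{-1}(hw').
\]
Write $[\alpha_1,\alpha_2]=\alpha_1K_1+\alpha_2K_2$. By \eqref{Vw} and \eqref{ints},
\begin{gather*}
\int w^2\V_0w=[\tfrac32,-\tfrac34],\qquad\int w\V_0h=\int h\Phi'=[3,-\tfrac54],\qquad\int w\V_1w=[0,-1],\\
\int w^2I_2'=[-\tfrac{32}9,\tfrac19],\qquad\int hI_2'=[-\tfrac{32}3,-\tfrac{20}{27}].
\end{gather*}
The six terms of \eqref{R3}, in their order, give
\begin{align*}
\ga^{-1}\int wR_3&=[0,-\tfrac12]+[0,-\tfrac14]+[\tfrac{10}3,-\tfrac16]+[-8,\tfrac14]+[0,\tfrac23]+[-\tfrac{10}3,\tfrac{11}6]\\
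&=[-8,\tfrac{11}6].
\end{align*}
We also need $\int\V_0I_2$. The term $w''$ contributes nothing. Neither does $\partial^{-1}(hw')$: we have $hw'=-i(p')^2+\cc$, and $\V_0\partial^{-1}(p')^2$ is holomorphic and $O(|x|^{-3})$ in the upper half plane. By \eqref{VW} and residues,
\[
\int\V_*\Gamma=16\pi a\sum_{k,l}(z_k-\bar z_l)^{-5}+\cc=0,
\]
while $\int V\Gamma=V\int wh=2\int h\Phi'$. Hence
\[
\int\V_0I_2=-\tfrac{32}3[\tfrac32,-\tfrac34]+\tfrac83[3,-\tfrac54]=[-8,\tfrac{14}3].
\]
Integrating by parts in the definition of $R_4$, we obtain
\begin{align*}
\ga^{-1}\int R_4&=\int\Big(F_4I_0'-(F_3'+G_2)I_1-gI_2'-\tfrac34wR_3-\V_1I_1-\V_0I_2\Big)\\
&=[0,-1]+[0,-\tfrac29]+[\tfrac83,-\tfrac89]+[\tfrac{16}3,-\tfrac{11}9]+[0,\tfrac{32}9]+[8,-\tfrac{14}3]\\
&=[16,-\tfrac{40}9].
\end{align*}
By \eqref{JK} this equals $\frac{16}3(8(A+B)-1)J$ on $\zeta$, which gives $f_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{three}]
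We take $\Omega=\Omega_\e$ with $\e$ small. Its elements are separated, and (i) is contained in Lemma \ref{exist}.

On the curve $\zeta$ we have $E_*=(A+B)^2+\ga(a-b)AB$, and $AB$ is positive and tends to zero as $d\to\infty$. Since $a\ne b$, the analytic function $A+B$ is not constant. Also $J\ne0$ for $d\ne0$, and $J\to0$ as $d\to\infty$. Hence $1,J,(A+B)J$ are linearly independent functions of $\beta$. Since $a(a-b)\ne0$, so are $1,f_1,f_2$.

To prove (ii), put $\chi_j=(\om_j/S_j)^2$. Lemma \ref{inelastic} gives, with a constant $c'\ne0$,
\begin{gather*}
\chi_1=1+2\e^{n+1}(f_1+o(1)),\qquad\chi_2=1+\e^3(c'f_2+o(1)),\\
\frac{\om_2\chi_2+\om_3\chi_3}{\om_2+\om_3}=1+O(|S_1-\om_1|+\e^6)=1+o(\e^{n+1}).
\end{gather*}
So the span of the $\chi_j$ contains three functions which tend to $1,f_1,f_2$ locally uniformly in $\beta$, uniformly in $\om$. It therefore has dimension three for small $\e$.

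To prove (iii), note that the plane curve $f=(f_1,f_2)$ is not contained in a line. So $(\beta_1,\beta_2)\mapsto f(\beta_1)+f(\beta_2)$ is a diffeomorphism on some closed disc. Let $\om^*\in\Omega_\e$ have the coordinates $(\e,E_*)$. Use the coordinates $\e^{-n}(1/\om_1-1/\e)$ and $\e^{-3}(E(\om)-E_*)$ on $\Sigma$. In them the map $(\beta_1,\beta_2)\mapsto S(S(\om^*,\beta_1),\beta_2)$ converges uniformly on the disc to this diffeomorphism. By Brouwer degree its image contains a nonempty open set $O$ when $\e$ is small. All the triples involved lie in $\Omega_\e$. We now fix $\e$.

Thus every point of $O$ is reached from $\om^*$ in two collisions. A collision can be reversed: after translations in $t$ and $x$, the solution $-\overline{Z(-t;\om,\beta)}$ has the form $Z(t;S(\om,\beta),\beta^*)$, and its outgoing widths are $\om$. The number $\beta^*$ is continuous in $(\om,\beta)$. Hence any two points of $O$ are joined through $\om^*$ by four collisions with uniformly bounded parameters.
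\end{proof}

\section{Recurrence, control of the width and blow-up}

We return to the torus. We take $m=0$ and four poles $z_0,\dots,z_3$ with total width $1$, and we put $Y=y_1+y_2+y_3$. Let $\Omega,O,M,Z,S$ be as in Proposition \ref{three}, and let $Q(\om)=\om_1^2+\om_2^2+\om_3^2$.

After a collision with parameters $(\om,\beta)$, the velocities are proportional to $\lambda_j=S_j(\om,\beta)^{-2}$. Put
\[
\theta(\om,\beta)=\frac{\lambda_1-\lambda_3}{\lambda_2-\lambda_3}.
\]
We call $(\om,\beta)$ \emph{resonant} if $\partial_\beta\theta\ne0$ and $\theta=p/q$ with coprime positive integers $p,q$. In this case three points which leave $0\in\T$ with velocities $\lambda_j$ are next all together at the time $\bar\tau$ and the place $\bar\psi$ given by
\[
\bar\tau=\frac{2\pi q}{\lambda_2-\lambda_3},\qquad\bar\psi=\bar\tau\lambda_3\pmod{2\pi}.
\]

\begin{lem}\label{dense}
For each $\om\in\Omega$, the pairs $(\beta,\bar\psi)$ with $(\om,\beta)$ resonant are dense in $\R\times\T$.
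\end{lem}

\begin{proof}
By Proposition \ref{three} (ii), the analytic functions $1$, $\theta$ and $\lambda_3/(\lambda_2-\lambda_3)$ of $\beta$ are linearly independent. So every interval has a subinterval on which $\partial_\beta\theta\ne0$ and $\lambda_3/(\lambda_2-\lambda_3)=\Psi(\theta)$, where $\Psi$ is not affine. Choose an interior value $\theta_0\notin\Z$ at which the derivative $\alpha$ of $\Psi$ is irrational. Let $q$ be a large prime and $p_0=\lfloor q\theta_0\rfloor$. For each fixed $k$ the fraction $(p_0+k)/q$ is in lowest terms, and as $q\to\infty$ the corresponding place is
\[
\bar\psi=2\pi q\Psi\Big(\frac{p_0+k}q\Big)=2\pi q\Psi\Big(\frac{p_0}q\Big)+2\pi k\alpha+o(1).
\]
Finitely many multiples of $2\pi\alpha$ meet every arc of a given length, so the lemma follows.
\end{proof}

\begin{defn}
A \emph{state} is a pair $(\bc,\beta)$ with $|\beta|\le M$ and
\[
\bc=(t,Y,x_0,X,\om)\in\R\times(0,1/4)\times\T^2\times\Omega.
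\]
It represents the solution whose poles at time $t$ are
\[
z_0=x_0-i(1-Y),\qquad z_j=X+YZ_j(0;\om,\beta),\quad j=1,2,3.
\]
Its \emph{phase} is $\phi=X-x_0$. A \emph{$\nu$-thread} is a $C^1$ family of states $(\bc(\beta),\beta)$, $\beta\in[-M,M]$, such that
\[
Y^{-2}|\partial_\beta t|+Y^{-1}|\partial_\beta Y|+|\partial_\beta x_0|+|\partial_\beta X|+|\partial_\beta\om|\le\nu.
\]
A thread $\bc^+$ \emph{follows} $\bc$ if there is a continuous map $\beta^+\mapsto\beta$ of $[-M,M]$ into itself such that the corresponding states $(\bc(\beta),\beta)$ and $(\bc^+(\beta^+),\beta^+)$ represent the same solution, with $t<t^+$.
\end{defn}

\begin{prop}\label{flight}
Let $(\bar\om,\bar\beta)$ be resonant, with $|\bar\beta|<M$ and $\bar\om^+=S(\bar\om,\bar\beta)\in\Omega$. For every $\delta>0$ there is $\nu_0>0$, and for every $\nu\in(0,\nu_0]$ there is $\ell_0>0$, such that the following holds. Every $\nu$-thread with $|\om(0)-\bar\om|\le\nu_0$ and $Y(0)\le\ell_0$ is followed by a $\nu$-thread. For corresponding states, each of the quantities
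\begin{gather*}
\om^+-\bar\om^+,\qquad\phi^+-\phi-\bar\psi,\qquad\frac{t^+-t}{Y^2}-\bar\tau,\\
\frac1{Y^+}-\frac1Y+\ga aQ(\bar\om^+)\big(P_1(\phi^+)-P_1(\phi)\big)
\end{gather*}
has size at most $\delta$, and $y_1,y_2,y_3\sim Y$ on $[t,t^+]$.
\end{prop}

\begin{proof}
Let $\ell=Y(0)$, and translate time so that $t(0)=0$. A hat denotes division by $\ell$. We use the slow time $\tau=t/\ell^2$, the fast time $\sigma=t/\ell^3$, and the variables
\[
U=(x_0,x_1,x_2,x_3,\hat y_1,\hat y_2,\hat y_3),
\]
which determine the poles. The \emph{free flow} is the motion with $dx_j/d\tau=\hat y_j^{-2}$ for $j=1,2,3$ and with $x_0,\hat y$ constant. All limits below are taken as $\ell\to0$.

\smallskip\noindent\emph{Step 1. Rescaled equations.}
Let $\hat y$ stay in a compact subset of $(0,\infty)^3$. Consider a cluster of one, two or three narrow poles, lifted so that they are within distance $1$ of each other. Assume that the other narrow poles are at a fixed positive distance from the cluster. For $j$ in the cluster, the functions $w$ and $Dw$ in \eqref{V2} differ from their analogues for the cluster on the line by functions which are uniformly analytic near $x_j$ and real on the real axis. Hence
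\begin{equation}\label{resc}
\frac{d\hat z_j}{d\sigma}=-\ga V_j^{\rm line}(\hat z)+\ell\alpha_{1j}+\ell\alpha_{2j}w_j(\hat z_j)+\ell^2\alpha_{3j}.
\end{equation}
Here $V^{\rm line}$ is the field of Section 3 for the cluster, and $w_j$ is the sum of the line solitons with poles $\hat z_k$, for $k\ne j$ in the cluster. The $\alpha_{lj}$ are functions of $U$, bounded in $C^2$, and $\alpha_{1j}$ is real. Also $dx_0/d\sigma=O(\ell^3)$ in $C^2$.

\smallskip\noindent\emph{Step 2. Leaving a triple collision.}
Fix a small $\tau_1>0$. Consider the value of $U$ at the slow time $\tau_1$ after, or before, a state. We claim that it converges in $C^1$, as a function of $(\hat Y,x_0,X,\om,\beta)$, to the point with the same $x_0$ and
\begin{equation}\label{leave}
x_j=X\pm\tau_1\hat y_j^{-2},\qquad
\hat y=\begin{cases}\hat YS(\om,\beta)&\text{after the state},\\ \hat Y\om&\text{before the state}.\end{cases}
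\end{equation}
Measure $\sigma$ from the time of the state. For $|\sigma|\le\sigma_0$, \eqref{resc} shows that $(z_j-X)/\ell$ converges in $C^1$ to $\hat YZ_j(\sigma/\hat Y^3;\om,\beta)$. For $\sigma_0\le|\sigma|\le\tau_1/\ell$ we use $\xi_j=(x_j-X)/\ell-\sigma\hat y_j^{-2}$. As long as $\xi$ is bounded and $\hat y$ is near its value in \eqref{leave}, the rescaled distances are comparable to $|\sigma|$. Then \eqref{far} and \eqref{resc} give
\[
\frac{d\hat y}{d\sigma}=O(|\sigma|^{-3}+\ell^2),\qquad\frac{d\xi}{d\sigma}=O(\sigma^{-2}+\ell),
\]
with the same bounds for the derivatives in $(\hat y,\xi,x_0,X)$. By continuity and Gronwall's inequality, $(\hat y,\xi)$ stays bounded in $C^1$, and $\hat y$ changes by $O(\sigma_0^{-2}+\ell)$ in $C^1$. Letting $\ell\to0$ and then $\sigma_0\to\infty$ proves the claim.

\smallskip\noindent\emph{Step 3. Binary collisions.}
Take a compact segment of a free trajectory with separated widths. Assume that $x_1,x_2,x_3$ never all coincide in $\T$, and that no two of them coincide at the endpoints. We claim that, near this segment, the true flow from the initial to the final time converges in $C^1$ to the free flow.

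Away from coincidences, \eqref{resc} for clusters of one pole shows that the vector field in slow time converges in $C^1$ to the free field. There are finitely many coincidences, and each involves a single pair $j<k$. Near one of them we use $r=\hat x_j-\hat x_k$ as the independent variable, on $|r|\le\delta_1/\ell$ with $\delta_1$ small and fixed. This is allowed by Lemma \ref{two}. The unknowns are $\hat y$ and the slow quantities, namely $\tau$, $x_0$, $x_k$ and the position of the third soliton.

By \eqref{resc}, $d\hat y/dr$ differs by $O(\ell\LR{r}^{-2}+\ell^2)$ from its value for two poles on the line, which is $O(\LR{r}^{-3})$ with all derivatives in $\hat y$. The $r$-derivatives of the slow quantities differ by $O(\ell\LR{r}^{-2}+\ell^2)$ from their free values, which are $O(\ell)$. These error bounds also hold for the first derivatives in the unknowns, and their integrals in $r$ are $O(\ell)$. By Gronwall's inequality and Lemma \ref{two}, $\hat y(r)$ differs from its initial value by $O(\LR{r}^{-2}+\ell)$ in $C^1$. So the transition map from $r=-\delta_1/\ell$ to $r=\delta_1/\ell$ is within $O(\ell)$ of the free one in $C^1$. This proves the claim.

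\smallskip\noindent\emph{Step 4. Matching.}
Write $\hat\bc=(\tau,\hat Y,x_0,X,\om)$. Run the solution of $(\hat\bc,\beta)$ forward, and that of $(\hat\bc^+,\beta^+)$ backward, to the slow time $\tau^+-\tau_1$. We require the two values of $U$ to agree, after the second values of $x_1,x_2,x_3$ are increased by $2\pi n_j$, where $n=(p,q,0)$. These are seven equations for the seven unknowns $(\beta,\hat\bc^+)$. By Steps 2 and 3 they converge in $C^1$ to a system equivalent to
\[
x_0^+=x_0,\qquad\hat Y^+\om^+=\hat YS(\om,\beta),\qquad X^++2\pi n_j=X+(\tau^+-\tau)\hat Y^{-2}\lambda_j.
\]
This system does not contain $\beta^+$. It reduces to $\theta(\om,\beta)=p/q$ and the explicit formulas $x_0^+=x_0$, $\hat Y^+=\hat Y$, $\om^+=S(\om,\beta)$,
\[
\tau^+=\tau+\frac{2\pi q\hat Y^2}{\lambda_2-\lambda_3},\qquad X^+=X+\frac{2\pi q\lambda_3}{\lambda_2-\lambda_3}.
\]
It is nondegenerate near $(\bar\om,\bar\beta)$, because $\partial_\beta\theta\ne0$. The implicit function theorem gives solutions $(\beta,\hat\bc^+)=\Theta_\ell(\hat\bc,\beta^+)$ of the true equations. They are defined for $(\tau,\hat Y,\om)$ in a fixed neighborhood of $(0,1,\bar\om)$, for all $x_0,X$ and for $|\beta^+|\le M$. Moreover $\Theta_\ell$ converges in $C^1$ to a map independent of $\beta^+$.

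Now substitute the given thread $\hat\bc=\hat\bc(\beta)$. If $\nu_0$ is small, the first component of $\Theta_\ell(\hat\bc(\beta),\beta^+)$ is a contraction of $[-M,M]$ in $\beta$. Its fixed point is a $C^1$ function of $\beta^+$ with derivative $o(1)$. The other components define a thread which follows the given one, and $\partial_{\beta^+}\hat\bc^+=o(1)$. It is a $\nu$-thread for small $\ell$. The first three estimates follow from the limit formulas, and the bounds on the widths from Steps 2 and 3.

\smallskip\noindent\emph{Step 5. The change of $Y$.}
In the present unit of time, Lemma \ref{exchange} reads
\[
\dot Y=\ga a\sum_{j=1}^3P_1'(x_j-x_0)+O(Y).
\]
By Steps 2 and 3 the positions converge to the free motion, uniformly on $[\tau,\tau^+]$. In that motion $x_j$ has the velocity $(Y\om_j^+)^{-2}$ with respect to $t$. Integration gives
\[
Y^+-Y=\ga aY^2Q(\om^+)\big(P_1(\phi^+)-P_1(\phi)\big)+o(\ell^2),
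\]
which implies the last estimate.
\end{proof}

We now combine eight flights into a cycle.

\begin{lem}\label{cycle}
There are a nonempty compact set $K\subset O\times\T$ and constants $\nu\in(0,1/(24M))$, $\ell_0>0$ and $C\ge1$ with the following property. Take a $\nu$-thread with $(\om(0),\phi(0))\in K$ and $Y(0)\le\ell_0$, and choose a sign. Then the thread is followed by a $\nu$-thread with $(\om^+(0),\phi^+(0))\in K$ such that, for corresponding states,
\[
C^{-1}\le\pm\Big(\frac1{Y^+}-\frac1Y\Big)\le C,\qquad C^{-1}\le\frac{t^+-t}{Y^2}\le C,
\]
and $C^{-1}Y\le y_j\le CY$ on $[t,t^+]$ for $j=1,2,3$.
\end{lem}

\begin{proof}
Fix $\om_\circ\in O$. The function $Q$ has no critical point on $\Sigma$, so there are $\om_\pm\in O$ with $\pm\ga a(Q(\om_\pm)-Q(\om_\circ))>0$. Let $K$ be a small compact neighborhood of $(\om_\circ,0)$.

Given $(\om^0,\phi^0)\in K$ and a sign, Proposition \ref{three} (iii) provides a chain $\om^i=S(\om^{i-1},\beta_i)$, $1\le i\le8$, with $\om^4=\om_\pm$ and $\om^8=\om_\circ$. Assign the phases $\phi^1=\phi^2=\phi^3=0$, $\phi^4=\dots=\phi^7=\pi$ and $\phi^8=0$. Then
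\begin{multline}\label{gain}
-\ga a\sum_{i=1}^8Q(\om^i)\big(P_1(\phi^i)-P_1(\phi^{i-1})\big)\\
=\ga a\big(Q(\om_\pm)-Q(\om_\circ)\big)\big(P_1(0)-P_1(\pi)\big)+O(|\phi^0|).
\end{multline}
This number has the chosen sign if $K$ is small. By Lemma \ref{dense} we can perturb $\beta_1,\dots,\beta_8$ in turn, changing the $\om^i$ and $\phi^i$ as little as we wish, so that each $(\om^{i-1},\beta_i)$ is resonant with $\bar\psi=\phi^i-\phi^{i-1}$. The left hand side of \eqref{gain} keeps its sign, and $(\om^8,\phi^8)$ stays in the interior of $K$.

Apply Proposition \ref{flight} eight times, choosing the tolerances from the last flight back to the first. This proves the assertion for all threads with $(\om(0),\phi(0))$ in a neighborhood of $(\om^0,\phi^0)$, for every sufficiently small $\nu$. The neighborhood does not depend on $\nu$. We cover $K$ by finitely many such neighborhoods for each sign, and then choose $\nu$, $\ell_0$ and $C$.
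\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The hypothesis is not affected by our change of the unit of time. If $T<\infty$ and $\eta(T-0)>0$, we extend $\eta$ by a constant to $[0,\infty)$. So we may assume that $T=\infty$ or $\eta(T-0)=0$. Multiplying $\eta$ by a constant, we may also assume that $\eta$ and its Lipschitz constant are at most a small number $\eta_0$. Then $\eta(t)\le\eta_0(T-t)$ if $T<\infty$.

We construct $\nu$-threads $\bc_0,\bc_1,\dots$, each following the previous one, with $(\om(0),\phi(0))\in K$, such that all their states satisfy
\begin{equation}\label{ind}
0\le t<T,\qquad\frac12\le\frac{\eta(t)}Y\le2.
\end{equation}
Let $\bc_0$ be constant, with $t=0$, $Y=\eta(0)$ and $(\om,\phi)\in K$. Given $\bc_n$, apply Lemma \ref{cycle} with the sign $+$ if $\eta(t)/Y\le1$ at $\beta=0$, and with the sign $-$ otherwise.

Along $\bc_n$ the ratio $\eta(t)/Y$ differs from its value at $\beta=0$ by at most $3\nu M\le1/8$. So it lies in $[1/2,9/8]$ in the first case and in $[7/8,2]$ in the second. For corresponding states we have $t^+-t\le4C\eta(t)^2<T-t$, and
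\[
\frac{\eta(t^+)}{Y^+}-\frac{\eta(t)}Y=\eta(t)\Big(\frac1{Y^+}-\frac1Y+O(\eta_0)\Big).
\]
For small $\eta_0$ the right hand side has the chosen sign and size at most $1/4$. Thus $\bc_{n+1}$ satisfies \eqref{ind}.

Compose the maps $\beta^+\mapsto\beta$ of the first $n$ cycles. The images of $[-M,M]$ form a decreasing sequence of nonempty compact sets. Choose $\beta$ in their intersection. For each $n$, the solution represented by $(\bc_0,\beta)$ performs $n$ cycles. During them it satisfies $y_1,y_2,y_3\sim\eta(t)$ and $y_0\sim1$, with constants independent of $n$. A cycle which starts at time $t$ lasts at least $\eta(t)^2/(4C)$, and $\eta$ is bounded below on compact subsets of $[0,T)$. Hence the solution exists and satisfies these bounds on all of $[0,T)$. The theorem follows from Proposition \ref{poles} and \eqref{norm}.
\end{proof}

The choice $\eta(t)=T-t$ gives the remaining cases of Theorem \ref{main}.

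\end{document}
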